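\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\e{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem{lemma}{Lemma}
\newtheorem{q}{Question}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\begin{document}
\title[Removing zero exponents]{Removing zero exponents by smooth perturbations: the case of nearly neutral center}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that nonuniform hyperbolicity is $C^\infty$ open and dense among volume preserving partially hyperbolic diffeomorphisms whose center is sufficiently close to neutral. The center may have any dimension and need not be integrable or carry a dominated splitting.
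\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold with a smooth probability volume $m$. A diffeomorphism preserving $m$ is \emph{nonuniformly hyperbolic} if at almost every point all its Lyapunov exponents are nonzero. Pesin~\cite{P77} described the ergodic properties of such maps. He conjectured that every volume preserving diffeomorphism can be $C^r$ approximated, $r>1$, by one with nonzero exponents on a set of positive volume; see~\cite{GT}. Persistent invariant tori show that full volume is too much to ask in general. It is a natural expectation for partially hyperbolic diffeomorphisms, where only the central exponents can vanish.

This problem is closely tied to the geometry of central foliations. A foliation is \emph{pathological} if some set of full volume is null inside every leaf. Shub and Wilkinson~\cite{SW} removed the zero exponent from the product of a toral automorphism with the identity of the circle, and an argument of Ma\~n\'e then showed that the central foliation becomes pathological. Hirayama and Pesin~\cite{HP} extended this argument to compact leaves of any dimension and conjectured that pathology is typical. Gogolev~\cite{G} proved this for a class of Anosov diffeomorphisms of the 3-torus and asked about generic perturbations of the product; for circle leaves see~\cite{AVW}. To settle such questions by Ma\~n\'e's argument one must be able to change the exponents of an arbitrary map by a smooth perturbation.

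Earlier results on removing zero exponents are of three kinds. First, there are expansions along families that start at a special system, such as an algebraic one~\cite{SW,R,D1}. They give examples, but not density. Second, the problem is solved in the $C^1$ topology, by work of Baraviera and Bonatti~\cite{BB} and of Avila, Crovisier and Wilkinson~\cite{ACW}. Those perturbations are not $C^2$ small, and Gogolev and Tahzibi~\cite[Section~2.2]{GT} ask for a smooth substitute. Third, the invariance principle~\cite{AV} gives $C^r$ density results for accessible, pinched and bunched maps with two-dimensional center, due to Marin~\cite{Ma} and to Liang, Marin and Yang~\cite{LMY}. These are the closest predecessors of our theorem. That method separates two exponents from each other. This suffices for symplectic maps with two-dimensional center, but it does not move a single exponent off zero. Open classes with nonzero central exponents of both signs are studied in~\cite{COSY}.

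Here we prove that \emph{nonuniformly hyperbolic diffeomorphisms contain a $C^\infty$ open and dense subset of the volume preserving partially hyperbolic diffeomorphisms with nearly neutral center.} This class contains $C^1$ neighborhoods of the classical examples. We assume nothing about the dimension of the center, accessibility or dynamical coherence.

\section{Preliminaries}

Put $d=\dim M$. All diffeomorphisms of $M$ are $C^\infty$ and preserve $m$. The topology is $C^\infty$ unless another is named.

\begin{definition}
Let $K>b>1$. A diffeomorphism $f$ belongs to $\U(b,K)$ if there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero continuous bundles, a Riemannian metric and $\lambda>0$ such that, with $\e=\lambda/K$, unit vectors of the three bundles satisfy
$$
e^{-b\lambda}<|Dfv^s|<e^{-\lambda},\qquad e^{-\e}<|Dfv^c|<e^{\e},\qquad e^{\lambda}<|Dfv^u|<e^{b\lambda}.
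$$
\end{definition}

This set is $C^1$ open. By the usual change of metric, it is enough to check the condition for an iterate. Put $k_-=\dim E^u$ and $k_+=\dim(E^u\oplus E^c)$. Let
$$
S_k(f)=\lim_{n\to\infty}\frac1n\int\log\|\wedge^kDf^n\|\,dm
$$
be the integrated sum of the $k$ largest exponents. The exponents of an ergodic $f$ are $\chi_k=S_k-S_{k-1}$. We call $k\in[k_-,k_+]$ a \emph{gap} of $f$ if $\chi_k>\chi_{k+1}$. Both $k_-$ and $k_+$ are gaps.

Let $M_k$ be the bundle of $k$-planes in $TM$, let $\hat f$ be the lift of $f$ to $M_k$, and put $J_f(x,V)=\log|\det Df|_V|$. By Oseledets' Theorem, at Lebesgue almost every $(x,V)$ the Birkhoff averages of $J_f$ converge to the sum of the $k$ largest exponents at $x$.

For $k_-\le k\le k_+$ the set
$$
\A_k(f)=\{(x,V):E^u(x)\subset V\subset E^u(x)\oplus E^c(x)\}
$$
is an attractor of $\hat f$. At $V=E^u\oplus V'$ with $V'\subset E^c$, the tangent space to the fiber is $\operatorname{Hom}(V,TM/V)$. The summand $\operatorname{Hom}(V',E^c/V')$ has exponential rates in $(-2\e,2\e)$. The other three summands have rates below $-\lambda+\e$. Hence $\hat f$ is partially hyperbolic on $\A_k$ when $K$ is large. We also allow $k=0$, with $M_0=\A_0=M$.

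We use the following standard facts~\cite{BP,HPS,P04}. There are arbitrarily small neighborhoods $U$ of $\A_k(f)$ such that $\hat g(\overline U)\subset U$ for all $g$ near $f$, and:
\begin{enumerate}
\item[(P1)] Every orbit segment in $U$ of a composition of such lifts carries an invariant splitting $\hat E^s\oplus\hat E^c\oplus\hat E^u$, close to the splitting on $\A_k(f)$. In $n$ steps $\hat E^s$ is contracted and $\hat E^u$ is expanded by a factor at least $C^{-1}e^{\lambda n/2}$. Lengths in $\hat E^c$ change by a factor at most $Ce^{3\e n}$.
\item[(P2)] For a single $g$, the bundle $\hat E^s$ is H\"older on $U$ and tangent to a foliation with uniformly smooth leaves. Lebesgue measure has conditional densities on its plaques with uniformly smooth logarithms. The set $\A_k(g)$ is laminated by uniformly smooth unstable leaves, which project to those of $g$.
\end{enumerate}

A \emph{$u$-state} is a probability measure on $\A_k(g)$, not necessarily invariant, whose conditional density on the unstable plaque through $z$ is proportional to
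$$
\rho_z(z')=\prod_{n\ge1}\frac{|\det D\hat g|_{\hat E^u}(\hat g^{-n}z)|}{|\det D\hat g|_{\hat E^u}(\hat g^{-n}z')|}.
$$
These densities are uniformly smooth, and $\hat g^{\pm1}$ take $u$-states to $u$-states. Ces\`aro limits of measures with uniformly log-Lipschitz densities on unstable plaques are invariant $u$-states~\cite{PS}, \cite[Section~11.2]{BDV}. In particular $m$, which is a $u$-state on $M$, is the projection of an invariant $u$-state on $\A_k(g)$. Finally, by Hopf's argument, a set invariant under a power of $g$ agrees mod~$0$ with a union of stable leaves, and also with a union of unstable leaves.

\section{Formulation of the result}

\begin{theoremA}
For every $d$ and $b>1$ there is $K$ such that, on any closed connected manifold of dimension $d$, the set $\U(b,K)$ contains an open and dense subset $\V$ with the following property. If $f\in\V$, then at almost every point all Lyapunov exponents of $f$ are nonzero, and so is the sum of the central exponents. Moreover, the Bernoulli diffeomorphisms are residual in $\U(b,K)$.
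\end{theoremA}

\begin{corB}
Nonuniform hyperbolicity holds on a $C^\infty$ open and dense subset of a $C^1$ neighborhood of $f_0$ in each of the following cases.
\begin{enumerate}
\item $f_0$ is partially hyperbolic and $\|Df_0^{\pm n}|_{E^c}\|$ grows subexponentially.
\item $f_0=A^n\times h$, where $A$ is Anosov, $h$ is an arbitrary volume preserving diffeomorphism of a closed connected manifold, and $n$ is large.
\end{enumerate}
\end{corB}

In the first case there is $b$ such that $f_0\in\U(b,K)$ for every $K$. In the second, $b$ depends only on $A$, and $K$ can be taken proportional to $n$. The first case includes time-one maps of Anosov flows, compact group extensions of Anosov systems, and non-Anosov affine diffeomorphisms of compact homogeneous spaces with positive entropy.

\begin{corC}
Suppose that $f\in\V$ has an invariant foliation tangent to $E^c$ whose leaves are compact and of uniformly bounded volume. Then this foliation is pathological. In particular, the central foliation is pathological for an open and dense set of perturbations of $A\times\mathrm{id}$, with any fiber.
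\end{corC}

This is Ma\~n\'e's argument, as in~\cite{SW,HP}. At almost every point the central Jacobian of $f^n$ grows exponentially as $n\to\infty$ or as $n\to-\infty$. If these points had positive volume in some leaf, the iterates of that leaf would have unbounded volume.

\section{Related questions}

We do not treat all partially hyperbolic diffeomorphisms. The constant $K$ is large, and we have not tried to optimize it.

\begin{q}
Is nonuniform hyperbolicity $C^\infty$ dense without any restriction on the central rates?
\end{q}

The main obstacle is the following. An orbit may follow another part of itself for $Z$ steps, and a local perturbation cannot distinguish the two passages. This costs a factor $e^{C\e Z}$ in our estimates, while our bound on its probability is of order $e^{-c\lambda Z}$.

\begin{q}
In Corollary~C, what are the conditional measures on the leaves when central exponents of both signs are present? Are they typically non-atomic?
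\end{q}

\section{Outline of the proof}

\begin{definition}
A diffeomorphism $f\in\U(b,K)$ is \emph{regular} if all its powers are ergodic, $m$ is its only invariant $u$-state on $M$, and $\int J_f\,d\nu=S_k(f)$ for every invariant $u$-state $\nu$ on $\A_k(f)$, $k_-\le k\le k_+$.
\end{definition}

We prove three lemmas, for $K$ large in terms of $d$ and $b$.

\begin{lemma}\label{dense}
Regular diffeomorphisms are dense in $\U(b,K)$.
\end{lemma}

\begin{lemma}\label{ld}
Let $f$ be regular and $k_-\le k\le k_+$.

\textup{(a)} For every $\eta>0$ there are $C,c>0$ such that, for all $g$ near $f$ and all $n\ge1$,
$$
m\left\{\left|\tfrac1n\log\|\wedge^kDg^n\|-S_k(f)\right|>\eta\right\}\le Ce^{-cn}.
$$

\textup{(b)} If $k$ is a gap, there are $C,c>0$ such that the following holds for all $g$ near $f$. Let $\nu$ be a measure on $M_k$ that projects to $m$ and has densities at most $A$ on the fibers. Then for every Lipschitz function $\psi$,
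$$
\left|\int\psi\circ\hat g^{n+1}d\nu-\int\psi\circ\hat g^{n}d\nu\right|\le CA\|\psi\|_{\mathrm{Lip}}\,e^{-cn}.
$$
For $\psi=J_g$ the integrals converge to $S_k(g)$. In particular, $S_k$ is continuous near $f$.
\end{lemma}

\begin{lemma}\label{move}
If $f$ is regular and $k<k'$ are gaps of $f$, then $S_{k'}-S_k$ is not constant on any neighborhood of $f$.
\end{lemma}

\begin{proof}[Proof of Theorem~A]
Let $\mathcal O\subset\U(b,K)$ be open and nonempty. By the three lemmas we may shrink it so that $S_{k_+}-S_{k_-}$ does not vanish on $\mathcal O$. Choose a regular $f\in\mathcal O$ with the least possible number of zero exponents.

Suppose this number is positive, and let $\chi_{k+1},\dots,\chi_{k'}$ be the zero exponents. Then $k$ and $k'$ are gaps. By Lemmas~\ref{move} and~\ref{ld}(b), there are open sets arbitrarily close to $f$ on which $S_{k'}-S_k\ne0$. They contain regular maps. For such a map at least one of $\chi_{k+1},\dots,\chi_{k'}$ is nonzero, and the other exponents stay nonzero by Lemma~\ref{ld}(a). This contradicts the choice of $f$.

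So $f$ has no zero exponents. By Lemma~\ref{ld}(a) and the Borel--Cantelli Lemma, the central exponents of every $g$ near $f$ are almost everywhere close to those of $f$. The union of the neighborhoods obtained in this way is $\V$. Ergodicity of all powers is a $G_\delta$ property, and it is dense by Lemma~\ref{dense}. Together with nonzero exponents it implies the Bernoulli property~\cite{P77}.
\end{proof}

The heart of the matter is Lemma~\ref{move}. Without domination, Oseledets spaces can form arbitrarily small angles, and there is no evident way to differentiate $S_k$. We therefore average over a finite-dimensional family of perturbations and integrate by parts in its parameters. This controls the averaged second derivative of $S_k$ along localized shears. That derivative contains a central term which we cannot compute. However, two suitable shears involving both $E^u$ and $E^s$ have the same unknown term. Their difference, summed over a basis of $E^c$, acts like a homothety of $E^c$, and so shifts all central exponents equally.

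Several ingredients have earlier sources. Borrowing expansion from a strong bundle is the idea of~\cite{SW,BB}. Obtaining transverse regularity of $u$-states from random perturbations goes back to Tsujii~\cite{T}; see also~\cite{Bo}. Leguil and Zhang~\cite{LZ} proved $C^r$ density of stable ergodicity under pinching and bunching conditions, which overlaps with the ergodicity part of Lemma~\ref{dense}. Independent perturbations in small balls, with control of close returns, are used in the $C^1$ topology by Tang and Li~\cite{TL}. Our integration by parts is a finite-dimensional form of Malliavin's method, combined with least squares shadowing~\cite{W}; compare~\cite{Ni}. Lemma~\ref{ld} follows Dolgopyat's large deviation argument~\cite{D2}, which is applied to projective bundles in~\cite{COSY}.

\section{Proofs}

Fix $f\in\U(b,K)$. The number of derivatives used below depends only on $d$. Constants $C,c>0$ may depend on $f$, while $C_*$ denotes constants depending only on $d$. Given a large integer $N$, we write $A\preceq B$ if $A\le e^{C\log^2N}B$.

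\subsection*{Random perturbations}
Cover $M$ by polynomially many balls of radius $N^{-11}$ in finitely many volume preserving charts. For each ball take a basis of the affine divergence free vector fields. Cut these off outside the ball of twice the radius, keeping the divergence zero (cut off a primitive of the corresponding closed $(d-1)$-form). This gives fields $W_a$ whose number and $C^r$ norms are bounded by powers of $N$. The \emph{noise of level $N$} is the time-one map $\phi_\omega$ of
$$
e^{-\log^2N}\sum_a\omega_aW_a.
$$
The $\omega_a$ are independent, with a fixed smooth density compactly supported in $(-1,1)$. Let $\varrho(\omega)$ be their joint density.

In every $C^r$ norm, $\phi_\omega$ tends to the identity faster than any power of $1/N$. In the $C^1$ norm,
$$
\partial_{\omega_a}\phi_\omega=e^{-\log^2N}W_a+O(N^Ce^{-2\log^2N}).
$$
Hence the map from $\omega$ to the volume preserving $1$-jet of $\phi_\omega$ at a point $x$ is a submersion. Its derivative has a right inverse of norm $\preceq1$, and involves only fields supported within $CN^{-11}$ of $x$.

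Let $P\subset M$ have at most $3N$ points. To \emph{switch off} the noise near $P$ means to omit the fields whose supports meet the $N^{-11}$-neighborhood of $P$. The submersion property then persists at distance at least $N^{-10}/4$ from $P$.

Given points $x_0,\dots,x_n$ with $n\le3N$, call $j$ \emph{crowded} if $x_j$ lies within $N^{-10}$ of $P$ or of some $x_l$ with $l\ne j$. Let $Z$ be the number of crowded indices. The next lemma is proved in the appendix.

\begin{lemma}\label{returns}
The following hold uniformly for $g$ near $f$.

\textup{(a)} $m\{x:d(g^ix,g^jx)\le s\}\le Cs$ whenever $i\ne j$.

\textup{(b)} If $N$ is large and $d(x_j,g^jx)\le N^{-10}/2$ for all $j$, then $\int e^{\lambda Z/10}dm(x)\le N^3$.
\end{lemma}

\subsection*{Integration by parts}
Embed $M$ in a Euclidean space and represent planes by orthogonal projections. This embeds $M_k$ in $\R^D$, with coordinates $z=(x,v)$ and with $D$ depending only on $d$. Let $\pi$ be a smooth retraction of a neighborhood onto $M_k$ whose $x$-component depends only on $x$. We extend maps and functions from $M_k$ by composing with $\pi$.

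For $0\le j<n\le3N$, let $F_j(z,\omega)$ be the lift of $h_j\circ\phi_\omega\circ h'$. Here $h_j$ is near $f$, and $h'$ is near the identity and moves points by less than $N^{-11}$. Regard $z_0,\dots,z_n,\omega$ as independent variables and put $G_j=z_{j+1}-F_j(z_j,\omega)$. A \emph{chain} is a solution of $G=0$ with $\pi z_0\in U$. For a smooth function $\Phi$ of all the variables, compactly supported in $(z_0,\omega)$, put
$$
\langle\Phi\rangle=\int\Phi|_{G=0}\;dz_0\,d\omega.
$$
Let $Y$ be a vector field defined near the chains in the support of $\Phi$. Then
\begin{align}
YG=0\quad&\Longrightarrow\quad\langle\dv(\Phi Y)\rangle=0,\label{ibp}\\
(\partial_t+Y)G=0\quad&\Longrightarrow\quad\partial_t\langle\Phi\rangle=\langle\partial_t\Phi+\dv(\Phi Y)\rangle,\label{ibpt}
\end{align}
where in the second line everything may depend on a parameter $t$. Indeed, the change from $(z_1,\dots,z_n)$ to $(G_0,\dots,G_{n-1})$ is triangular with Jacobian one. In the new coordinates both formulas are the divergence theorem in the free variables $(z_0,\omega)$. The same proof applies to any triangular system, with any free variables.

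We now construct such fields. Choose smooth functions $\beta_j$ of $x_0,\dots,x_n$, with polynomially bounded derivatives, such that $\beta_j=1$ if $j$ is not crowded, and $\beta_j=0$ if $x_j$ is within $N^{-10}/2$ of $P$ or of another $x_l$. On the support of $\beta_j$, let $\sigma_j$ be the Moore--Penrose inverse of $\partial_\omega F_j$. Its derivatives are $\preceq1$, and $\partial_\omega F_j\,\sigma_j$ is the orthogonal projection $P_j$ onto the tangent space of $M_k$ at $F_j(z_j,\omega)$. The range of $\sigma_j$ involves only fields supported within $CN^{-11}$ of $x_j$. Therefore $\beta_j\,\partial_\omega F_l\,\sigma_j=0$ for $l\ne j$.

It follows that the vector $Y$ with components $w_j$ along $z_j$ and $\sum_j\beta_j\sigma_ju_j$ along $\omega$ satisfies $YG=\mathcal L(w,u)$, where
\begin{equation}\label{lin}
\mathcal L(w,u)_j=w_{j+1}-A_jw_j-\beta_jP_ju_j,\qquad A_j=\partial_zF_j.
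\end{equation}
This identity holds off the set of chains as well. The \emph{base system} is~\eqref{lin} for the maps on $M$. The \emph{vertical system} is~\eqref{lin} for vectors with zero $x$-component, with $u_j$ first projected to the tangent space of the fiber.

\begin{lemma}\label{inverse}
On every chain $\mathcal L$ has a right inverse of norm at most $N^Ce^{3\e Z}$. Hence $\mathcal L^\dagger=\mathcal L^*(\mathcal L\mathcal L^*)^{-1}$ is a smooth right inverse near the chains, and on them its derivatives of order $r$ are $\preceq e^{6(r+1)\e Z}$. The same holds for the base and vertical systems.
\end{lemma}

\begin{proof}
Split $\R^D$ along the chain into $\hat E^u$ and $(D\pi)^{-1}(\hat E^s\oplus\hat E^c)$, using (P1). Solve for the unstable components backwards from $w_n^u=0$. Solve for the other components forwards from $w_0^{cs}=0$. In doing so, take $u_j=-A_jw_j^{cs}$ if $j$ is not crowded, and $u_j=0$ otherwise. Then nothing is propagated forwards for more than $Z$ consecutive steps, which gives the bound. Vertical vectors grow by at most $Ce^{3\e n}$ in $n$ steps, so the vertical system needs only the forward part.

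The inverse $\mathcal L^\dagger$ has the least norm among right inverses, and $\|(\mathcal L\mathcal L^*)^{-1}\|=\|\mathcal L^\dagger\|^2$. Since the derivatives of $\mathcal L$ are $\preceq1$, differentiating the formula for $\mathcal L^\dagger$ gives the remaining bounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{dense}]
Let $\phi^{(N)}$ be independent noises of level $N$, and put
$$
g=f\circ\phi^{(N_0)}\circ\phi^{(N_0+1)}\circ\cdots.
$$
The composition converges in $C^\infty$, and $g$ is as close to $f$ as we wish if $N_0$ is large. We show that $g$ is almost surely regular.

Fix $k=0$ or $k_-\le k\le k_+$, and let $\bar d=\dim M_k$. Cover $\A_k(f)$ by finitely many charts $\theta$ with values in $\R^{\bar d}$, in which $\hat E^s$ and $\hat E^c\oplus\hat E^u$ are within angle $1/100$ of two complementary coordinate subspaces. Write covectors accordingly as $\xi=(\xi',\xi'')$. Take a subordinate partition of unity near $\A_k(f)$, and let $\zeta$ be one of its members. Put
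$$
\Gamma=\{|\xi''|\ge|\xi'|/2\},\qquad\psi_\xi=\zeta e^{i\xi\cdot\theta}.
$$
We claim that almost surely
\begin{equation}\label{fourier}
\int_\Gamma\Big|\int\psi_\xi\,d\nu\Big|\,d\xi<\infty\quad\text{for every $u$-state $\nu$ on $\A_k(g)$.}
\end{equation}
Take a large $\xi\in\Gamma$ and put $N=\lceil2\kappa^{-1}\log|\xi|\rceil$. The number $\kappa<\lambda/4$ will be fixed in Step~2, with $\kappa/\lambda$ depending only on $d$.

\smallskip
\emph{Step 1: smoothing the initial measure.} Let $\nu'=\hat g^{-N}_*\nu$. For small $s\in\R^D$ put
$$
H(s)=\int\psi_\xi(\hat g^N(z+s))\,d\nu'(z).
$$
The $u$-state $\nu'$ is a mixture, of bounded total weight, of measures $\gamma_*(\rho(q)dq)$. Here $\gamma$ parametrizes an unstable plaque, $\rho$ has compact support, and both are uniformly smooth.

For one such measure consider orbits of $\hat g$ with $z_0=\gamma(q)+s$, where $q$ is the only free variable. The linearized system has a right inverse of norm at most $N^Ce^{3\e N}$. To see this, solve for the unstable components backwards, match the one at time zero by a variation of $q$, and solve for the rest forwards. Using the least norm inverse as in Lemma~\ref{inverse}, and applying~\eqref{ibpt} $r=\bar d+2$ times, we get
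$$
\|D^rH\|\le N^Ce^{C_*\e N}|\xi|^r.
$$

Let $\eta_\xi$ be a compactly supported mollifier of scale $|\xi|^{-2}$, with integral one and vanishing moments of orders $1,\dots,r-1$. Put
$$
a_\xi(z)=\int\eta_\xi(z_0-z)\,\psi_\xi(\hat g^Nz_0)\,dz_0.
$$
If $\e/\kappa$ is small in terms of $d$, Taylor's formula gives
\begin{equation}\label{moll}
\Big|\int\psi_\xi\,d\nu-\int a_\xi\,d\nu'\Big|=\Big|H(0)-\int H\eta_\xi\Big|\le N^Ce^{C_*\e N}|\xi|^{-r}\le C|\xi|^{-\bar d-1}.
\end{equation}

\smallskip
\emph{Step 2: a second moment.} We show that, for $z$ in a fixed neighborhood of $\A_k(f)$ in $\R^D$,
\begin{equation}\label{second}
\E|\partial^\alpha a_\xi(z)|^2\le C|\xi|^{-2\bar d-2},\qquad|\alpha|\le D.
\end{equation}
Condition on all levels of the noise except $N$. The expectation becomes an integral $\langle\Phi e^{i\xi\cdot\theta(z_N)}\rangle$ over two chains $(z_j)$ and $(z_j')$ with the same $\omega$, where
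$$
\Phi=\partial^\alpha\eta_\xi(z_0-z)\,\partial^\alpha\eta_\xi(z_0'-z)\,\zeta(z_N)\,\overline{\psi_\xi(z'_N)}\,\varrho(\omega).
$$
Take for $P$ the base points of the second chain. The fields associated with~\eqref{lin} then annihilate the equations of the second chain.

We seek a solution of $\mathcal L(w,u)=0$ with $\xi\cdot D\theta(w_N)/|\xi|=1$. Substitute
$$
w_j=e^{-\kappa(N-j)}\tilde w_j,\qquad u_j=e^{-\kappa(N-j-1)}\tilde u_j.
$$
This replaces $A_j$ by $e^{-\kappa}A_j$, and the proof of Lemma~\ref{inverse} still applies. The extra equation can be met by adding a homogeneous solution. Indeed, since $\xi\in\Gamma$, there is a bounded vector $\tilde w_N\in\hat E^c\oplus\hat E^u$ on which $\xi\cdot D\theta/|\xi|$ equals one. Propagate it backwards to the last index $j<N$ that is not crowded and create it there by $\tilde u_j$. If there is no such index, propagate it to time zero.

Thus the enlarged system has a right inverse of norm at most $N^Ce^{4\kappa Z}$. Its least norm inverse gives a smooth field $Y$ with $YG=0$ and $Y(\xi\cdot\theta(z_N))=|\xi|$. The derivatives of $Y$ are $\preceq e^{C_*\kappa Z}$. Those of its $z_0$-component carry the further factor $e^{-\kappa N}\le|\xi|^{-2}$, which compensates for each differentiation of $\eta_\xi$. We have $|\Phi|\le C|\xi|^{8D}\varrho$, and the derivatives of $\varrho$ of bounded order have bounded integrals. So $r'=8D+2\bar d+3$ applications of~\eqref{ibp} give
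$$
|\langle\Phi e^{i\xi\cdot\theta(z_N)}\rangle|\preceq|\xi|^{8D-r'}\sup_{\omega,P}\int e^{C_*\kappa Z}dm.
$$
Fix $\kappa$ with $C_*\kappa\le\lambda/10$. Since $N\asymp\log|\xi|$, Lemma~\ref{returns}(b) proves~\eqref{second}.

By Sobolev's inequality, the supremum of $|a_\xi|$ over a smaller fixed neighborhood of $\A_k(f)$ has expectation at most $C|\xi|^{-\bar d-1}$. Together with~\eqref{moll}, this gives~\eqref{fourier} after integration over $\xi$. From now on fix $g$ satisfying~\eqref{fourier} for all $k$ and all charts.

\smallskip
\emph{Step 3: ergodicity.} Let $A\subset M$ have positive measure and be invariant under a power of $g$. The normalized restriction of $m$ to $A$ is a $u$-state. So the Fourier transform of $\zeta1_Am$ is integrable over $\Gamma$. Outside $\Gamma$ it is $O(|\xi|^{-d-1})$, by integration by parts along stable plaques, on which $1_A$ is essentially constant. Hence $1_A$ agrees almost everywhere with a continuous function. Since $M$ is connected, $m(A)=1$.

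\smallskip
\emph{Step 4: invariant $u$-states.} Let $\nu$ be an invariant $u$-state on $\A_k(g)$. For $k>0$ put $\psi=J_g-S_k(g)$. For $k=0$ let $\psi$ be any smooth function with $\int\psi\,dm=0$. We must show that $\int\psi\,d\nu=0$.

The Birkhoff averages $h_n$ of $\psi$ tend to zero Lebesgue almost everywhere, by Step~3. They are uniformly bounded, and so are their derivatives along $\hat E^s$. It suffices to prove that $\int h_n\zeta\,d\nu\to0$. Work in the chart, and multiply $h_n$ by a fixed cutoff equal to one on the support of $\zeta$.

A smooth conical and dyadic partition of frequencies gives $\zeta\nu=\nu_*+\sum_R\nu_R$, with $R=1,2,4,\dots$. Here $\nu_*$ is a bounded function, by~\eqref{fourier}. Each $\nu_R$ has $L^1$ norm at most $C$ and Fourier support in $\{|\xi|\asymp R,\ |\xi'|\ge|\xi''|\}$. The integral of $h_n$ against any single term tends to zero. It remains to prove, for some $c>0$ and uniformly in $n$, that
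\begin{equation}\label{tail}
\Big|\int h_n\nu_R\Big|\le CR^{-c}.
\end{equation}

Let $\Pi(z)$ be the orthogonal projection onto $\hat E^s(z)$. The divergence theorem on stable plaques and (P2) give
$$
\Big|\int h_n\tr(\Pi\,DW)\Big|\le C\|W\|_{L^1}
$$
for every smooth vector field $W$. For a fixed value $\Pi_0$ of $\Pi$, apply the Fourier multiplier $\Pi_0\xi/(i|\Pi_0\xi|^2)$ to $\nu_R$. The resulting field $W_0$ satisfies $\tr(\Pi_0DW_0)=\nu_R$. Moreover, $R|W_0|+|DW_0|$ is bounded by the convolution of $|\nu_R|$ with $CR^{\bar d}(1+R|z|)^{-\bar d-1}$, whatever $\Pi_0$ is.

Glue these fields by a partition of unity of scale $R^{-1/2}$, taking for $\Pi_0$ a value of $\Pi$ on each piece. As $\Pi$ is H\"older, the glued field $W$ satisfies $\|W\|_{L^1}\le C/R$ and $\|\tr(\Pi\,DW)-\nu_R\|_{L^1}\le CR^{-c}$ on the support of the cutoff. This proves~\eqref{tail}.
\end{proof}

\subsection*{Derivatives of the averaged growth}
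From now on $k_-\le k\le k_+$. We add a coordinate $y\in\R$ to $M_k$, and let a diffeomorphism $g$ act on it by $y\mapsto y+J_g$. Thus $(V,y)$ is a decomposable $k$-vector of length $e^y$, up to sign. We count $y$ among the vertical coordinates $v$.

Lemma~\ref{inverse} remains true for the vertical system. Indeed, $\mathrm{SL}_d$ acts transitively on nonzero decomposable $k$-vectors, all maps commute with translations of $y$, and the new coordinate adds at most a factor $CN$ to the growth of vertical vectors.

Give $z_0$ a fixed smooth compactly supported density $\varrho_0$. Choose it so that the resulting law of $(x,V)$ is supported in $U$, projects to $m$, and has bounded densities on the fibers. We study
$$
T=\E\,y_n=\langle y_n\varrho_0\varrho\rangle.
$$

An \emph{insertion} is an extra step $z\mapsto z+H$ placed in the chain. Here $H$ is a smooth function of a parameter $t$ and of the current and preceding points. It vanishes at $t=0$ and does not depend on the $y$-coordinates. Its component $H^x$ depends only on $t$ and the current $x$.

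Let $\gamma,\delta\in(0,1]$. The insertion has \emph{size $\gamma$ at scale $\delta$} if, at $t=0$, the derivatives of $(H^x/\delta,H^v)$ up to order five in the variables $t,x_j/\delta,v_j$ are $O(\gamma)$. It is \emph{carried} by a set $E$ of pairs $(x_0,\omega)$ if $H$ vanishes near every unperturbed chain with $(x_0,\omega)\notin E$. The number $Z$ always refers to the chain without insertions.

\begin{lemma}\label{response}
There is a probability measure $\mu$ on the parameters $\omega$, depending only on the noise, with the following property. Consider insertions $H_a$ with parameters $t_a$, of sizes $\gamma_a$ at a common scale $\delta$, carried by sets $E_a$. If the derivative $\partial_t^\alpha$ has order at most three and involves every $t_a$, then
$$
|\partial_t^\alpha T(0)|\preceq\prod_a\gamma_a\int_{\bigcap E_a}e^{C_*\e Z}\,d(m\times\mu).
$$
The bound is uniform in $\delta$.
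\end{lemma}

\begin{proof}
Give each extra step its own variable and equation, with $\beta=0$. At $t=0$ these steps are the identity, so Lemma~\ref{inverse} applies there. The operators $\mathcal L^\dagger$ are therefore defined for small $t$ too. Call a function \emph{tame} if its derivatives up to order three in $t,x_j/\delta,v_j,\omega$ are $\preceq e^{C_*\e Z}$ on the chains at $t=0$. The coefficients of the base and vertical systems are tame, hence so are their inverses $\mathcal L^\dagger$.

We solve $(\partial_{t_a}+Y_a)G=0$ in two stages. First solve the base system with right side $\partial_{t_a}H_a^x$. This gives a field $Y'$, with components along $x$ and $\omega$, which is $\gamma_a\delta$ times a tame field. Since $\delta\,\partial_xG^v$ is tame, $Y'G^v$ is $\gamma_a$ times a tame function.

Next solve the vertical system with right side $\partial_{t_a}H_a^v-Y'G^v$. This gives a field $Y''$ with no $x$-components and with $Y''G^x=0$. The sum $Y_a=Y'+Y''$, written in the variables $(x/\delta,v,\omega)$, is $\gamma_a$ times a tame field. It vanishes near the chains outside $E_a$.

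Now apply~\eqref{ibpt} repeatedly to $y_n\varrho_0\varrho$. All dependence on $t_a$ enters through $H_a$. So each resulting term contains, for each $a$, a factor that is $O(\gamma_a)$ times a tame bound and vanishes outside $E_a$. Also $|y_n|\le CN$. The lemma follows if $\mu$ is the normalization of $\sum_{|\alpha|\le3}|\partial^\alpha\varrho|\,d\omega$, a measure of mass at most $N^C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{move}]
Suppose that $S_{k'}-S_k$ is constant near $f$. Fix a point $o$ and a volume preserving chart centered at $o$ in which $E^u(o)$, $E^c(o)$ and $E^s(o)$ are coordinate subspaces. Let $\ell\to\infty$, and put
$$
N=\ell^4,\qquad t_0=e^{-\ell^3},\qquad\delta=e^{-\ell^2},\qquad s=e^{-C_1b\lambda\ell},
$$
where $C_1$ is a large constant depending only on $d$. Let $\B$ be the ball of radius $s$ about $o$. Let $\zeta$ be a fixed bump function rescaled to have support in $\B$, and put $I=\int\zeta^2dm\asymp m(\B)$.

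Take the noise of level $N$, switched off near $P=\{f^jo:|j|\le\ell\}$, and put $f_\omega=f\circ\phi_\omega$. Then $f_\omega^j=f^j$ on $\B$ for $|j|\le\ell$.

For $L=N$ and $L=2N$ consider the chain of $L+2\ell$ steps of $f_\omega$. Call $i$ a \emph{middle time} if $\ell<i\le\ell+L$. Let $\Psi_i$ be the final value of $y$ as a function of $z_i$, for fixed $\omega$. Adding a constant to $y_i$ adds the same constant to $\Psi_i$.

Over the chart, a matrix $B$ generates a vertical vector field $\partial_B$ by its action on $k$-vectors. Extend $B\otimes B'\mapsto\partial_B\partial_{B'}$ linearly to a map $Q\mapsto\partial_Q$ on tensors, and set
$$
\Theta_{k,L}(Q)=\sum_{i\text{ middle}}\E\big[\zeta(x_i)^2\,\partial_Q\Psi_i(z_i)\big].
$$
Make the same definitions for $k'$. For any quantity with these indices write
$$
\Delta\Theta=(\Theta_{k',2N}-\Theta_{k',N})-(\Theta_{k,2N}-\Theta_{k,N}).
$$
Steps 1 and 2 will show that
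\begin{equation}\label{zero}
\Delta\Theta(B\otimes B)=o(I)\quad\text{for every matrix $B=w\otimes\xi$ with $\xi(w)=0$.}
\end{equation}
Steps 3 and 4 will contradict this.

\smallskip
\emph{Step 1: the second derivative is negligible.} Fix a compactly supported divergence free field $X$ on $\R^d$. For $q\in\B$ let $\psi^t$ be the flow of $X_q(x)=\delta X((x-q)/\delta)$. Insert its lift at all middle times, and call the resulting expectation $T_{k,L}(t)$. It is the averaged growth under
$$
f_\omega^\ell\circ g^L\circ f_\omega^\ell,\qquad g=\psi^t\circ f_\omega.
$$
For $|t|\le t_0$ the map $g$ tends to $f$ in $C^\infty$, uniformly in $q$ and $\omega$.

For fixed $\omega$, the law of $(x_\ell,V_\ell)$ has fiber densities at most $e^{C\ell}$. The growth during the last $\ell$ steps is a function with Lipschitz norm at most $e^{C\ell}$. Hence Lemma~\ref{ld}(b) gives
$$
T_{k,2N}(t)-T_{k,N}(t)=N\,\E S_k(g)+O(e^{-cN}),
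$$
and the same holds for $k'$. By our assumption, $\Delta T(t)$ is constant on $[-t_0,t_0]$ up to $O(e^{-cN})$.

The lifted flow of $X_q$ is an insertion of size $1$ at scale $\delta$. The third derivative $T'''_{k,L}(t)$ is a sum of $L^3$ mixed derivatives for such insertions into the chain with parameter $t$. The base points of that chain lie within $t_0e^{C\ell}$ of a $g$-orbit. Lemmas~\ref{response} and~\ref{returns}(b) thus give $|T'''_{k,L}(t)|\preceq1$. By Taylor's formula,
\begin{equation}\label{flat}
|\Delta T''(0)|\preceq t_0^{-2}e^{-cN}+t_0,\qquad\text{so}\qquad\Delta T''(0)=O(\delta^{d+1}).
\end{equation}

\smallskip
\emph{Step 2: averaging over the position.} Give each middle time its own parameter, so that $T''(0)=\sum_{i,j}\partial_{t_i}\partial_{t_j}T(0)$. We integrate this against $\delta^{-d}\zeta(q)^2dq$.

For $i\ne j$, Lemma~\ref{response} involves only chains with both $x_i$ and $x_j$ in the support of $X_q$. After integration in $q$ the term is therefore
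$$
\preceq\int_{d(x_i,x_j)\le C\delta}e^{C_*\e Z}d(m\times\mu)\preceq\delta^{1/2},
$$
by Lemma~\ref{returns} and the Cauchy--Schwarz inequality.

For $i=j$ the term is $\E[\hat X_q^2\Psi_i(z_i)]$, where $\hat X_q=X_q\cdot\nabla+\partial_{DX_q}$ is the lifted field. In $\hat X_q^2$, the terms that differentiate $\Psi_i$ in the base direction have coefficients $O(\delta)$. The remaining terms are
$$
\partial_{(X_q\cdot\nabla)DX_q}+\partial_{DX_q\otimes DX_q}.
$$
Since $\dv X=0$, we have $\int(X\cdot\nabla)DX=0$. Integration in $q$ convolves the coefficients with $\zeta^2$, which varies at scale $s\gg\delta$. Therefore
$$
\delta^{-d}\int\hat X_q^2\,\zeta(q)^2dq=\zeta^2\partial_{Q(X)}+\mathcal D,\qquad Q(X)=\int_{\R^d}DX\otimes DX.
$$
The operator $\mathcal D$ is a finite sum of terms $a(x)\partial$ and $a(x)\partial\partial'$. Here $\partial$ and $\partial'$ are translations or fields $\partial_B$ from a fixed finite list, and $\|a\|_{C^5}\le\delta e^{C\ell}$. Apply Lemma~\ref{response} at scale $1$ to the flows of $a\partial$ and of a fixed cutoff of $\partial'$. It gives $|\E[\mathcal D\Psi_i(z_i)]|\preceq\delta e^{C\ell}$.

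Combining these estimates with~\eqref{flat}, we obtain
$$
\Delta\Theta(Q(X))=O(\delta^{1/3})=o(I).
$$
The same bound holds for each tensor in the linear span of the $Q(X)$. This span is finite-dimensional, hence closed.

Given $w$ and $\xi\ne0$ with $\xi(w)=0$, choose $w'$ with $\xi(w')=1$ and a bump function $\eta$. Put
$$
h=R^{-2}\eta(x)\cos(R\,\xi(x)),\qquad X=(w'\cdot\nabla h)w-(w\cdot\nabla h)w'.
$$
Then $\dv X=0$ and $DX=-\eta\cos(R\,\xi(x))\,B+O(1/R)$, where $B=w\otimes\xi$. As $R\to\infty$, the tensor $Q(X)$ tends to a positive multiple of $B\otimes B$. So $B\otimes B$ lies in the span, and~\eqref{zero} is proved.

\smallskip
\emph{Step 3: only one block matters.} The splitting at $o$ decomposes $\wedge^k\R^d$ into summands $\wedge^iE^u\otimes\wedge^jE^c\otimes\wedge^lE^s$. Let $\Pi$ be the projection onto
$$
\wedge^{k_-}E^u\otimes\wedge^{k-k_-}E^c
$$
along the other summands. Consider fixed smooth families $A_\tau$ and $A'_\tau$ that equal the identity at $\tau=0$, each a positive scalar times the $k$-th exterior power of a matrix. Let $T_i[A](t)$ be the value of $T$ when $A_{t\zeta(x_i)}$ is applied to the $k$-vector at a single middle time $i$. We claim that if $\Pi A_\tau\Pi=\Pi A'_\tau\Pi$ for all $\tau$, then
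\begin{equation}\label{block}
\Big|\frac{d^r}{dt^r}\big(T_i[A]-T_i[A']\big)(0)\Big|\preceq e^{-\lambda\ell/4}I,\qquad r=1,2.
\end{equation}
The same holds, with the same proof, for $\zeta^2$ in place of $\zeta$.

For $x\in\B$ put $D_+(x)=\wedge^kDf^\ell(x)$ and $D_-(x)=\wedge^kDf^\ell(f^{-\ell}x)$. Let $j_+$ and $j_-$ be the corresponding unstable Jacobians for $x=o$. On the distinguished summand, $D_\pm(o)$ multiplies lengths by $j_\pm$, up to a factor $Ce^{C_*\e\ell}$. Every other summand lacks an unstable factor or contains a stable one, so there the norm is at most $Cj_\pm e^{-\lambda\ell+C_*\e\ell}$.

In local trivializations $\|D_\pm(x)-D_\pm(o)\|\le Cse^{C_*b\lambda\ell}$, which is at most $Ce^{-\lambda\ell}$ by the choice of $C_1$. Consequently
$$
D_+(x)A_\tau D_-(x)=D_+(o)\,\Pi A_\tau\Pi\,D_-(o)+O(j_+j_-e^{-\lambda\ell+C_*\e\ell}).
$$
This also holds for the derivatives in $\tau$, and for $A'$. A unit $k$-vector representing a plane of $U$ over $f^{-\ell}x$ has distinguished component bounded below. So its image under $D_+(x)D_-(x)$ has length at least $cj_+j_-e^{-C_*\e\ell}$.

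Let $H(t,z_{i-\ell})$ be the difference between the points $z_{i+\ell}$ obtained by using $A$ and by using $A'$. Then $H^x=0$. By the preceding estimates, the derivatives of $H$ in $t$ and $v$ up to order five at $t=0$ are $O(e^{-\lambda\ell+C_*\e\ell})$. Any derivative involving $x/\delta$ is $O(\delta e^{C\ell})$, which is smaller still. For large $K$, therefore, $H$ is an insertion at time $i+\ell$ of size $e^{-\lambda\ell/2}$ at scale $\delta$, carried by $\{x_i\in\B\}$.

Insert $A'$ with parameter $t_1$ and $H$ with parameter $t_2$. Then $T_i[A](t)=T(t,t)$ and $T_i[A'](t)=T(t,0)$. The derivative in~\eqref{block} is a sum of partial derivatives that all involve $t_2$. By Lemma~\ref{response}, H\"older's inequality and Lemma~\ref{returns}(b), it is
$$
\preceq e^{-\lambda\ell/2}\int_{x_i\in\B}e^{C_*\e Z}d(m\times\mu)\preceq e^{-\lambda\ell/2}m(\B)^{1-1/p},
$$
provided that $pC_*\e\le\lambda/10$. Take $p=4dC_1b$, so that $m(\B)^{-1/p}\le Ce^{\lambda\ell/4}$. This proves~\eqref{block}. It is the only place where $K$ must be large in terms of $b$.

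\smallskip
\emph{Step 4: two shears.} Let $e_u$ and $e_s$ be coordinate vectors in $E^u(o)$ and $E^s(o)$, and let $e_j$ run over the coordinate basis of $E^c(o)$. Upper indices denote the dual basis. For $a=\pm1$ put
$$
B_j^a=(e_u+e_j+e_s)\otimes\big(ae^u+e^j-(1+a)e^s\big),\qquad E_j=e_j\otimes e^j.
$$
The matrices $B_j^a$ are of the kind allowed in~\eqref{zero}. Their squares vanish, so $\exp(\tau B_j^a)=1+\tau B_j^a$.

For any rank one matrix, $\wedge^k(1+\tau w\otimes\xi)=1+\tau\,w\wedge\iota_\xi$. Hence
$$
\Pi\wedge^k(1+\tau B_j^a)\,\Pi=(1+a\tau)\Pi+\tau\,(e_j\wedge\iota_{e^j})\Pi=\Pi A'_\tau\Pi,
$$
where
$$
A'_\tau=(1+a\tau)\wedge^k\Big(1+\frac{\tau}{1+a\tau}E_j\Big).
$$
Let $h_j(\tau)$ be the value of $\Psi_i$ at the image of $z_i$ under $1+\tau E_j$. It does not depend on $a$. Applying $A'_\tau$ at time $i$ gives the value $\log(1+a\tau)+h_j(\tau/(1+a\tau))$. Its second derivative at zero is
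$$
-1+h_j''(0)-2a\,h_j'(0).
$$
Subtract the cases $a=1$ and $a=-1$, and sum over $j$. By~\eqref{block}, up to an error $\preceq e^{-\lambda\ell/4}I$,
$$
\E\big[\zeta^2\partial_{Q_*}\Psi_i\big]=-4\,\E\big[\zeta^2\partial_{E}\Psi_i\big],
$$
where $Q_*=\sum_j(B_j^{1}\otimes B_j^{1}-B_j^{-1}\otimes B_j^{-1})$ and $E=\sum_jE_j$.

Now $\Pi\wedge^k(1+\tau E)\Pi=(1+\tau)^{k-k_-}\Pi$. Apply~\eqref{block} with $r=1$ and with $\zeta^2$, comparing with the scalar family $(1+\tau)^{k-k_-}$. Since $x_i$ has law $m$, we get $\E[\zeta^2\partial_E\Psi_i]=(k-k_-)I$, with the same error. Summing over the middle times gives
$$
\Theta_{k,L}(Q_*)=-4(k-k_-)LI+o(I),
$$
and likewise for $k'$. Thus
$$
\Delta\Theta(Q_*)=-4(k'-k)NI+o(I),
$$
which contradicts~\eqref{zero}.
\end{proof}

\section{Appendix}

It remains to prove Lemmas~\ref{returns} and~\ref{ld}. Both rest on bounded distortion along unstable leaves.

\begin{proof}[Proof of Lemma~\ref{returns}]
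Write $x_j=g^jx$, and let $x_j$ vary in a small unstable plaque. For $l<j$ the point $x_l$ is a uniformly contracting function of $x_j$. Hence the set where $d(x_j,x_l)\le s$ has diameter at most $Cs$, and relative measure at most $Cs$. The same holds with a point of $P$ in place of $x_l$. Covering $M$ by finitely many foliation boxes gives (a).

Put $r=N^{-10}$. For (b) it suffices to treat the true orbit, with crowding defined by the radius $2r$. Call $j$ \emph{late} if $x_j$ is within $4r$ of the set $P_j=P\cup\{x_l:l<j\}$. A crowded index that is not late has a partner $l>j$ within distance $2r$. This partner is late, and two such indices cannot share a partner. So there are at least $Z/2$ late indices.

Define
$$
h_j=\sum_{z\in P_j}\big(1+d(x_j,z)/r\big)^{-1},
$$
counting the points of $P_j$ with multiplicity. Then $h_j\ge1/5$ if $j$ is late. By the first paragraph, the average of $h_j$ over an unstable plaque at time $j$ is at most $CNr\log(1/r)\le N^{-8}$. On such a plaque, for $i<j$, the function $\log h_i$ has Lipschitz constant at most $2r^{-1}e^{-\lambda(j-i)}$.

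Let $\tau=\lceil10\lambda^{-1}\log N\rceil$, and let $j_1<\dots<j_q$ be spaced at least $\tau$ apart. Then $h_{j_1}\cdots h_{j_{q-1}}$ has uniformly bounded distortion on the plaques at time $j_q$. By induction,
$$
\int h_{j_1}\cdots h_{j_q}\,dm\le(CN^{-8})^q.
$$
If $Z\ge2q\tau$, there are $q$ late indices with this spacing. There are at most $(4N)^q$ ways to choose them, so $m\{Z\ge2q\tau\}\le N^{-5q}$ for large $N$. Since $e^{2\tau\lambda/10}\le CN^2$, summing over $q$ proves (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ld}]
(a) Let $\psi_g$ be uniformly Lipschitz functions on $M_k$ that depend continuously on $g$; here $k=0$ is allowed. Write $\Sigma_n$ for their Birkhoff sums under $\hat g$. Assume that $\int\psi_f\,d\nu<0$ for every invariant $u$-state of $f$. We claim that
\begin{equation}\label{dev}
\nu\{\Sigma_n\ge0\}\le Ce^{-cn}
\end{equation}
for all $g$ near $f$ and all $u$-states $\nu$ of $g$.

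Use a metric on $M_k$ in which the unstable leaves are expanded in one step. Let $\mathcal S_g$ be the set of probability measures on $\A_k(g)$ whose conditional densities on unstable plaques have $a$-Lipschitz logarithms. For $a$ large, $\mathcal S_g$ contains the $u$-states and is preserved, up to normalization, by the maps $\nu\mapsto\hat g_*(e^{t\psi_g}\nu)$ with $0\le t\le1$. The sets $\mathcal S_g$ are compact and depend upper semicontinuously on $g$, because unstable plaques depend continuously on $g$.

Ces\`aro limits of measures in $\mathcal S_f$ are invariant $u$-states. Hence there is $n_0$ with $\int\Sigma_{n_0}d\nu\le-2$ on $\mathcal S_f$. For $g$ near $f$, the integral is at most $-1$ on $\mathcal S_g$. For a small fixed $t>0$ it follows that $\int e^{t\Sigma_{n_0}}d\nu\le1-t/2$ on $\mathcal S_g$. The invariance of $\mathcal S_g$ gives $\int e^{t\Sigma_{jn_0}}d\nu\le(1-t/2)^j$, which implies~\eqref{dev}.

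For the upper bound in (a), apply~\eqref{dev} on $M$, with $\nu=m$ and
$$
\psi_g=\tfrac1{n_1}\log\|\wedge^kDg^{n_1}\|-S_k(f)-\eta/2.
$$
The assumption holds for large $n_1$, because $m$ is the only invariant $u$-state of $f$. By subadditivity, $\log\|\wedge^kDg^n\|\le\Sigma_n+n(S_k(f)+\eta/2)+C$.

For the lower bound, apply~\eqref{dev} on $\A_k(g)$, with $\psi_g=S_k(f)-\eta-J_g$ and with a $u$-state that projects to $m$. The assumption holds because $f$ is regular, and the $n$-th Birkhoff sum of $J_g$ is at most $\log\|\wedge^kDg^n\|$.

(b) The ratio of the $k$-th singular value of $Dg^n$ to the next one is
$$
\frac{\|\wedge^kDg^n\|^2}{\|\wedge^{k-1}Dg^n\|\,\|\wedge^{k+1}Dg^n\|}.
$$
It exceeds $e^{cn}$ outside a set of measure $Ce^{-cn}$. This follows from (a) if $k_-<k<k_+$, and from domination if $k=k_\pm$.

A linear map with such a gap sends all $k$-planes, except for a set of exponentially small measure, exponentially close to a single plane. Both $\nu$ and $\hat g_*\nu$ project to $m$ and have fiber densities at most $CA$. Comparing their images under $\hat g^n$ fiber by fiber gives the stated inequality. By Oseledets' Theorem, the Ces\`aro limit of $\int J_g\circ\hat g^n\,d\nu$ is $S_k(g)$. For a fixed $\nu$ the convergence is uniform in $g$, so $S_k$ is continuous near $f$.
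\end{proof}

\end{document}
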